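\documentclass[a4paper]{amsart}
\usepackage{amssymb,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\divo}{div}

\title{Riesz potentials and nonlinear parabolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The pointwise gradient bound by caloric Riesz potentials, known for single equations, holds for the evolutionary $p$-Laplace system with vector-valued measure data. It holds for every $p>2n/(n+1)$ and fails for every other $p>1$. The coefficients need only have Dini mean oscillation in $L^1$ at the point considered.
\end{abstract}

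\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Results}

The model problem of this paper is the system
\begin{equation}\label{model}
u_t-\divo(\gamma(x,t)|Du|^{p-2}Du)=\mu ,
\end{equation}
where $u$ and the finite measure $\mu$ take values in $\R^m$. For $m=1$, $p\ge2$ and Dini continuous coefficients, Kuusi and Mingione \cite{KM} bounded $Du$ pointwise by a caloric Riesz potential of $\mu$. Their comparison estimates come from truncating the difference of two solutions, which does not give a coercive term when $m>1$. We prove the bound for all $m$, in the optimal range of $p$, and under a weaker condition on the coefficients.

More generally, we consider
\begin{equation}\label{eq}
u_t-\divo a(x,t,Du)=\mu\qquad\text{in }\Omega_T=\Omega\times(-T,0),
\end{equation}
where $\Omega\subset\R^n$ is bounded and open and $n\ge2$. The Carath\'eodory field $a\colon\Omega_T\times\R^{m\times n}\to\R^{m\times n}$ is $C^1$ in $z\ne0$ and satisfies
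\begin{equation}\label{asp}
|a|+|\partial_za|H(z)\le LH(z)^{p-1},\qquad
\langle\partial_za\,\zeta,\zeta\rangle\ge\nu H(z)^{p-2}|\zeta|^2 ,
\end{equation}
where $H(z):=(s^2+|z|^2)^{1/2}$, $s\ge0$ and $0<\nu\le L$. We always assume that one of the following cases occurs:
\begin{itemize}
\item[(A)] $m\ge1$ and $a(x,t,z)=\gamma(x,t)H(z)^{p-2}z$ with a scalar function $\gamma$;
\item[(B)] $m=1$, $a$ is $C^2$ in $z\neq0$, and $|\partial_z^2a|\le LH(z)^{p-3}$;
\item[(C)] $m=1$, with no further structure.
\end{itemize}

We write $X=(x,t)$ and $N=n+2$. As in \cite{KM}, the intrinsic cylinders and potentials are
\[
Q^\lambda_\varrho(X_0):=B_\varrho(x_0)\times(t_0-\lambda^{2-p}\varrho^2,t_0),\qquad
{\bf I}^\mu_{1,\lambda}(X_0;r):=\int_0^r\frac{|\mu|(Q_\varrho^\lambda(X_0))}{\varrho^{N-1}}\frac{d\varrho}{\varrho},
\]
and the index $\lambda$ is dropped when $\lambda=1$. The dependence of $a$ on $x$ is measured by
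\[
\Theta(x,y,t):=\sup_{z\ne0}\frac{|a(x,t,z)-a(y,t,z)|}{H(z)^{p-1}},
\]
which equals $|\gamma(x,t)-\gamma(y,t)|$ in case (A). In cases (A) and (B) we set
\begin{equation}\label{omega}
\omega_\lambda(X_0;\varrho):=\fint_{Q^\lambda_\varrho(X_0)}\fint_{B_\varrho(x_0)}\Theta(x,y,t)\,dy\,dx\,dt .
\end{equation}
In case (C) the averages in \eqref{omega} are replaced by essential suprema. Finally,
\[
{\bf D}_\lambda(X_0;r):=\int_0^r\omega_\lambda(X_0;\varrho)\frac{d\varrho}{\varrho}.
\]
Only measurability is required in the time variable.

\begin{remark}[Solutions]\label{sola}
Put $\kappa:=\max\{1,p-1\}$. An \emph{energy solution} is a distributional solution in $C^0([-T,0];L^2)\cap L^p(-T,0;W^{1,p})$ with $\mu\in L^1$. We call $u$, with gradient $Du$, a \emph{SOLA} if there are energy solutions $u_i$, with data $\mu_i\to\mu$ in the sense of distributions, such that
\[
\int_{\Omega_T}\big(|u_i-u|^\kappa+|Du_i-Du|^{p-1}\big)\to0
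\]
and
\begin{equation}\label{limsup}
\limsup_i|\mu_i|(B\times(t_1,t_2))\le|\mu|(\overline B\times[t_1,t_2))
\end{equation}
for every cylinder $B\times(t_1,t_2)\subset\Omega_T$; here $\mu$ is extended by zero. This class contains the energy solutions and the SOLA of \cite{KM}. For $p\le 2-1/(n+1)$ the limit $Du$ is the usual generalized gradient, and it need not be integrable. We call $X_0$ a \emph{Lebesgue point} of $Du$ if there is a matrix $Du(X_0)$ such that $\fint_{Q_\varrho(X_0)}|Du-Du(X_0)|^{p-1}\to0$ as $\varrho\to0$.
\end{remark}

\subsection{Intrinsic and explicit potential bounds}
Except in Theorems \ref{ell} and \ref{sharp}, we assume that $p>2n/(n+1)$. We put
\[
q_0:=\max\Big\{p-2,\frac{n(2-p)}2\Big\},\qquad
\beta_0:=\min\Big\{1,\frac{(n+1)p-2n}{2}\Big\}>0 .
\]

\begin{theorem}[Intrinsic bound]\label{main}
Let $u$ be a SOLA to \eqref{eq} and let $q>q_0$. There is a constant $c\equiv c(n,m,p,\nu,L,q)$ with the following property. If $Q_r^\lambda(X_0)\subset\Omega_T$, $c\,{\bf D}_\lambda(X_0;r)\le1$ and
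\begin{equation}\label{hyp}
c\,{\bf I}^\mu_{1,\lambda}(X_0;r)+c\Big(\fint_{Q_r^\lambda(X_0)}(|Du|+s)^q\Big)^{1/q}\le\lambda ,
\end{equation}
then $X_0$ is a Lebesgue point of $Du$ and
\[
|Du(X_0)|\le\lambda .
\]
The same holds if the average in \eqref{hyp} is replaced, for some $y_0\in\R^m$, by
\begin{equation}\label{zero}
\Big(\fint_{Q_r^\lambda(X_0)}\Big(\frac{|u-y_0|}{r}+s\Big)^\kappa\Big)^{1/\kappa}.
\end{equation}
\end{theorem}

Only cylinders with vertex $X_0$ appear in the hypotheses, so the coefficients need not be continuous in any neighbourhood of $X_0$. The next three theorems use the uniform version of the condition:
\begin{equation}\label{dmo}
\omega_\lambda(X;\varrho)\le\omega^*(\varrho)\ \text{ whenever }Q^\lambda_\varrho(X)\subset\Omega_T,\qquad
\int_0^1\omega^*(\varrho)\frac{d\varrho}\varrho<\infty .
\end{equation}
In case (A) it is satisfied near the origin by $\gamma=1+|\log|x||^{-1/2}$, which is not Dini continuous; see \cite{DK}.

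\begin{theorem}[Bound on standard cylinders]\label{classic}
Let $u$ be a SOLA to \eqref{eq}, let $q>q_0$ and assume \eqref{dmo}. There are $c\equiv c(n,m,p,\nu,L,q)$ and $R_0>0$, the latter depending also on $\omega^*$, such that
\[
|Du(X_0)|\le c\,[{\bf I}_1^\mu(X_0;r)]^{1/\beta_0}+c\Big(\fint_{Q_r(X_0)}(|Du|+s+1)^q\Big)^{1/(q-q_0)}
\]
whenever $Q_r(X_0)\subset\Omega_T$, $r\le R_0$ and the right hand side is finite. Every such $X_0$ is a Lebesgue point of $Du$.
\end{theorem}

For $p\ge2$ and $q=p-1$ both outer exponents equal one, and the estimate has exactly the form of \cite[Theorem 1.2]{KM}.

\begin{theorem}[Gradient continuity]\label{cont}
Let $u$ be a SOLA to \eqref{eq} and assume \eqref{dmo}. If ${\bf I}_1^\mu(\cdot\,;r)\to0$ locally uniformly in $\Omega_T$ as $r\to0$, then $Du$ is continuous.
\end{theorem}

\subsection{Existence, and stationary problems}
The pointwise theory also yields the compactness needed to solve the system for an arbitrary measure.

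\begin{theorem}[Existence]\label{exist}
Assume \eqref{dmo}. For every finite $\R^m$-valued measure $\mu$ there is a SOLA to \eqref{eq} whose approximating solutions vanish on the parabolic boundary of $\Omega_T$.
\end{theorem}

For the stationary problem
\begin{equation}\label{elleq}
-\divo a(x,Du)=\mu\qquad\text{in }\Omega
\end{equation}
every $p>1$ is allowed. Here SOLA are defined as in Remark \ref{sola}, using $W^{1,p}$-solutions, the exponent $\kappa:=p-1$, and the condition $\limsup_i|\mu_i|(B)\le|\mu|(\overline B)$ for balls.

\begin{theorem}[Elliptic bound]\label{ell}
Let $1<p<\infty$ and $q>0$, and let $u$ be a SOLA to \eqref{elleq} in case {\rm(A)} or {\rm(B)}. There is $c\equiv c(n,m,p,\nu,L,q)$ such that
\[
|Du(x_0)|^{p-1}\le c\int_0^r\frac{|\mu|(B_\varrho(x_0))}{\varrho^{n-1}}\frac{d\varrho}\varrho+c\Big(\fint_{B_r(x_0)}(|Du|+s)^q\Big)^{(p-1)/q}
\]
whenever $B_r(x_0)\subset\Omega$, $c\,{\bf D}(x_0;r)\le1$ and the right hand side is finite. Every such $x_0$ is a Lebesgue point of $Du$.
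\end{theorem}

\subsection{Optimality and comparison with earlier estimates}
The lower bound on $p$ in the parabolic results cannot be relaxed, even if much stronger norms are used.

\begin{theorem}[Sharpness of the range]\label{sharp}
Let $1<p\le2n/(n+1)$, $m=1$, $a(z)=|z|^{p-2}z$ and $0<q<\infty$. For every $\eps>0$ there is an energy solution in a neighbourhood of $\overline{Q_1(0)}$, with bounded datum $\mu$ and with $Du$ continuous near $0$, such that
\[
{\bf I}_1^\mu(0;1)+\|u\|_{L^\infty(Q_1)}+\|Du\|_{L^q(Q_1)}\le\eps,\qquad |Du(0)|\ge1/\eps .
\]
\end{theorem}

For single equations with Dini continuous coefficients, the intrinsic bound is due to Kuusi and Mingione when $p\ge2$ and $q=p-1$ \cite{KM}, and when $2-1/(n+1)<p\le2$ and $q=1$ \cite{KMs}. Dong and Zhu \cite{DZ} covered $2n/(n+1)<p\le2-1/(n+1)$, with $q>\max\{q_0,(n+2)/(2n+2)\}$. Case (C) of Theorem \ref{main} contains these three bounds.

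The main new case is (A). For systems with measure data, the Riesz potential bound was proved in the elliptic case with $p\geq2$ in \cite{KMv}; see \cite{CKW} for Orlicz growth. For parabolic systems, the gradient estimates of \cite{KMr,KMb} reach the borderline space $L(N,1)$, but they require the datum to be a function. To our knowledge, the bound for \eqref{model} with $m>1$ and $p\neq 2$ is new even when $\gamma\equiv1$. The same applies to Theorem \ref{ell} for systems with $p<2$; the corresponding scalar theory is in \cite{DM,DZe,NP}.

Dini mean oscillation in $L^1$ is the condition of Dong and Kim \cite{DK} for linear equations. Nonlinear elliptic results under mean oscillation conditions are in \cite{HLO,LO,XZ}. The potential estimates of Xu and Zhao \cite{XZ} are scalar and use $L^2$-means, and the case of $L^1$-means is pointed out there as a challenging problem. It is covered by Theorem \ref{ell}. We make no claim about the endpoint $q=q_0$, or about mean oscillation conditions in case (C).

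\subsection{Techniques}
The central step is Lemma \ref{trunc}. On an intrinsic cylinder it replaces $u$ by a \emph{bounded} map $U$ which solves the same system, up to errors that are \emph{linear} in the mass of $\mu$. Only $u$ itself is truncated, so the radial structure in (A) gives the required sign. After that, $U$ minus an affine map is an admissible test function.

Near an affine map with nonzero slope, testing bounds the quadratic energy by the first power of the data, plus a superlinear power of the excess. The linearization error is quadratic too. Hence an $L^1$-estimate for linear systems gives an excess decay which is linear both in $\mu$ and in the $L^1$-oscillation of the coefficients.

Several ingredients are borrowed. The level set estimates follow \cite{BDGO,KiM,LSS}, with radial test functions as in \cite{DHM,KMv}. The equation for $U$ is a renormalization in the sense of \cite{BM}. Separating a degenerate from a nondegenerate regime, and linearizing in the latter, follows \cite{KMv}. Our final iteration is a version of the exit time arguments of \cite{KM}.

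\section{Preparations}

\subsection{Notation and scaling}
Constants $c\ge1$ and small exponents $\alpha,\beta>0$ may change from line to line. They depend only on $n,m,p,\nu,L$ unless stated otherwise. Cylinders without an indicated vertex have vertex $0$, affine maps depend on $x$ only, and $p'=p/(p-1)$. Cut-off functions vanish near the parabolic boundary.

To \emph{rescale} $Q^\lambda_r(X_0)$ to $Q_1$ means to pass to
\[
\tilde u(x,t)=\frac{u(x_0+rx,t_0+\lambda^{2-p}r^2t)-y_0}{\lambda r},\qquad y_0\in\R^m .
\]
The new field is $\lambda^{1-p}a(\cdot,\cdot,\lambda z)$. It satisfies the same assumptions with $s/\lambda$ in place of $s$, and
\[
|\tilde\mu|(Q_\varrho)=\frac{|\mu|(Q^\lambda_{r\varrho}(X_0))}{\lambda r^{N-1}},\qquad
\tilde\omega(0;\varrho)=\omega_\lambda(X_0;r\varrho).
\]

For $\lambda\ge1$ put $r_\lambda:=r\min\{1,\lambda^{(p-2)/2}\}$ and $P=P(X;r,\lambda):=Q^\lambda_{r_\lambda}(X)$. Then $P\subset Q_r(X)$ and $|P|=\lambda^{-q_0}|Q_r|$. A direct computation gives
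\begin{equation}\label{P}
\begin{gathered}
\fint_P\Big(\frac{|Du|+s}\lambda\Big)^q\le\lambda^{q_0-q}\fint_{Q_r(X)}(|Du|+s)^q,\\
\fint_P\Big(\frac{|u|}{\lambda r_\lambda}\Big)^\kappa\le\lambda^{-\beta_0}\fint_{Q_r(X)}\Big(\frac{|u|}{r}\Big)^\kappa,\\
\frac{|\mu|(P)}{\lambda r_\lambda^{N-1}}\le\lambda^{-\beta_0}\frac{|\mu|(Q_r(X))}{r^{N-1}},\qquad
\frac{{\bf I}^\mu_{1,\lambda}(X;r_\lambda)}\lambda\le\lambda^{-\beta_0}{\bf I}^\mu_1(X;r).
\end{gathered}
\end{equation}

\emph{In the rest of this section $Q_1$ lies in the domain and $s\le1$.} Set
\[
\V(z_1,z_2):=(s+|z_1|+|z_2|)^{p-2}|z_1-z_2|^2 .
\]
Omitting the variables $(x,t)$, we have the standard consequences of \eqref{asp}
\begin{equation}\label{mono}
\begin{gathered}
\V/c\le\langle a(z_1)-a(z_2),z_1-z_2\rangle\le|a(z_1)-a(z_2)||z_1-z_2|\le c\V,\\
\langle a(z),z\rangle\ge|z|^p/c-c,\qquad |z_2|^p\le c\V+cH(z_1)^p .
\end{gathered}
\end{equation}
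For $0\le\theta\le2L$ and $\eps>0$ we also have
\begin{equation}\label{young}
\theta H(z_1)^{p-1}|z_1-z_2|\le\eps\V(z_1,z_2)+c(\eps)\theta^2H(z_1)^p .
\end{equation}
Indeed, this is clear if $|z_1-z_2|\le K\theta H(z_1)$. Otherwise $\V$ is at least $c^{-1}K\min\{1,(1+2LK)^{p-2}\}$ times the left hand side, and this factor tends to infinity with $K$.

Let $\Phi(\tau):=\tau$ for $0\le\tau\le1$ and $\Phi(\tau):=\tau^\kappa$ for $\tau\ge1$. We use freely that $\Phi(\tau_1+\tau_2)\le c\Phi(\tau_1)+c\Phi(\tau_2)$, and that $\Phi(\tau)$ is comparable to $\tau$ on bounded intervals. The excess is
\[
E(\varrho):=\min_{\ell\text{ affine}}\fint_{Q_\varrho}\Phi\Big(\frac{|u-\ell|}\varrho\Big),
\]
and $\xi(\varrho)$ denotes the gradient of a fixed minimizer. Any affine $\ell$ satisfies $|\ell|\ge\varrho|D\ell|/c$ on at least half of $B_\varrho$. Therefore
\begin{equation}\label{slope}
E(\varrho)+\Phi(|\xi(\varrho)-D\ell|)\le c\fint_{Q_\varrho}\Phi\Big(\frac{|u-\ell|}\varrho\Big)\qquad\text{for every affine }\ell .
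\end{equation}

\subsection{Known a priori estimates}
If $v_t=f+\divo G$ in $Q_\varrho$, then for some $y_0\in\R^m$
\begin{equation}\label{poinc}
\fint_{Q_\varrho}|v-y_0|\le c\varrho\fint_{Q_\varrho}(|Dv|+|G|+\varrho|f|),
\end{equation}
and the same holds with suprema in place of averages. To see this, use Poincar\'e's inequality on time slices, and use the equation to control the variation in time of a smooth spatial mean of $v$.

For $\varphi$ vanishing on the lateral boundary and $d\ge1$ we have \cite[Chapter I, Proposition 3.1]{DB}
\begin{equation}\label{sob}
\int|\varphi|^{p(n+d)/n}\le c(n,p,d)\Big(\int|D\varphi|^p\Big)\Big(\sup_t\int|\varphi|^d\,dx\Big)^{p/n}.
\end{equation}

\begin{theorem}\label{known}
Let $\varrho\in\{1/4,1/8\}$. Let $w$ be an energy solution to \eqref{eq} in $Q_{2\varrho}$ with $\mu=0$ and $\sup|w|+\int|Dw|^p\le M$. There are $c$ and $\alpha$, depending also on $M$, such that:
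\begin{itemize}
\item[(i)] $\int_{Q_\varrho}|Dw|^{p+\alpha}\le c$;
\item[(ii)] if $a$ does not depend on $x$, then $\|Dw\|_{C^{0,\alpha}(Q_\varrho)}\le c$.
\end{itemize}
\end{theorem}

Part (i) is the theorem of Kinnunen and Lewis \cite{KL}. Their interior estimate applies up to the top of the cylinder, because $w$ can be continued to later times as a $p$-caloric map with zero lateral values. Part (ii) goes back to DiBenedetto and Friedman \cite{DF,DB}. In case (A) it is contained in \cite[Theorem 1.1]{BDGLS}. For $m=1$ and measurable time dependence, see \cite[Section 2.3]{KM} when $p\ge2$, and \cite[Section 3]{KMs}, \cite[Section 3]{DZ} when $p\le2$.

\begin{lemma}\label{linear}
Let $\mathcal A(t)$ be measurable, with $|\mathcal A|\le\Lambda$ and $\langle\mathcal A\zeta,\zeta\rangle\ge|\zeta|^2/\Lambda$ on $\R^{m\times n}$. Let $v,f,R\in L^1(Q_{1/4})$ satisfy $v_t-\divo(\mathcal A(t)Dv)=f+\divo R$. Then $v=v_1+v_2$, where, with $c\equiv c(n,m,\Lambda)$,
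\[
\int_{Q_{1/4}}|v_1|\le c\int_{Q_{1/4}}(|f|+|R|),\qquad
\sup_{Q_{1/8}}\big(|v_2|+|D^2v_2|+|\partial_tv_2|\big)\le c\int_{Q_{1/4}}|v_2| .
\]
\end{lemma}

\begin{proof}
The Fourier transform in $x$ turns the system into a linear ordinary differential equation. It shows that the fundamental matrix has the form $\Gamma=(t-\tau)^{-n/2}K_{t,\tau}(x/\sqrt{t-\tau})$, with $K_{t,\tau}$ bounded in the Schwartz class. In particular $\|\Gamma\|_{L^1(\R^n)}\le c$ and $\|D\Gamma\|_{L^1(\R^n)}\le c(t-\tau)^{-1/2}$. Extend $f$ and $R$ by zero and define $v_1$ by Duhamel's formula. This gives the first bound.

The map $v_2:=v-v_1$ solves the homogeneous system. Let $\eta$ be a cut-off function equal to one on $Q_{1/6}$. Then $\eta v_2$ solves the system with a right hand side $g_0+\divo g_1$, where $g_0,g_1$ vanish on $Q_{1/6}$ and are bounded by $c|v_2|$. All $x$-derivatives of $\Gamma$ are bounded away from the pole. So Duhamel's formula bounds $v_2$ and $D^2v_2$ on $Q_{1/8}$, and the system then bounds $\partial_tv_2$.
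\end{proof}

\subsection{Reduction to bounded maps}
No regularity in $x$ is used in this subsection. If $u$ is an energy solution and $G\in C^2(\R^m)$ has bounded first and second derivatives, then $G'(u)$ times a cut-off function is an admissible test function, by Steklov averaging.

\begin{lemma}\label{tail}
There is $\eps_1\in(0,1/2)$, depending only on $n,m,p,\nu,L$, with the following property. Let $0<\delta\le1$, and let $u$ be an energy solution with $\int_{Q_1}\Phi(|u|)\le2\eps_1$ and $|\mu|(Q_{15/16})\le2\delta$. Then
\begin{equation}\label{taileq}
\int_{Q_{3/4}\cap\{|u|>4\}}\big(|u|^\kappa+|Du|^{p-1}+|u|^{-2}|Du|^p\big)\le c\delta .
\end{equation}
\end{lemma}

\begin{proof}
For $0<\vartheta<\min\{1,p-1\}$ put
\[
\chi:=1+p/n,\qquad q_1:=\max\{1,(1+\vartheta)(p-1)\},\qquad q_2:=p-1-\vartheta+p/n .
\]
As $\vartheta\to0$ we have $q_1\to\kappa$ and $q_2\to p-1+p/n$. The last number exceeds $\kappa$ precisely because $p>2n/(n+1)$. Fix $\vartheta$ so small that $q_2>\kappa$ and
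\begin{equation}\label{interp}
q_1=(1-\varsigma)\kappa+\varsigma q_2\qquad\text{with }0\le\varsigma<1/\chi .
\end{equation}
For $1\le k\le4$ let
\[
S(k):=Q_{1-k/16}\cap\{|u|>k\},\qquad Y(k):=\int_{S(k)}|u|^\kappa,\qquad Z(k):=\int_{S(k)}|u|^{q_2}.
\]
Both functions are nonincreasing, $Y\le Z$, and $Y(1)\le2\eps_1\le1$. Moreover $Z$ is finite, since $u\in L^{p(n+2)/n}(Q_1)$.

\emph{Energy estimate.} Let $0<\tau\le1$ and $k+\tau\le4$. Put $G(y):=g(|y|)$, where $g(0)=0$ and
\[
g'(\rho)=1-\big(1+(\rho-k)_+^2\big)^{-\vartheta/2}.
\]
Then $0\le g'\le1$, $0\le g''\le c$, and
\[
\min\{g''(\rho),g'(\rho)/\rho\}\ge g'(\rho)\rho^{-1-\vartheta}/c .
\]
The left hand side bounds the eigenvalues of $G''$ from below. In case (A) we have
\[
\langle a(Du),D[G'(u)]\rangle=\gamma H(Du)^{p-2}\sum_{i=1}^n\langle G''(u)D_iu,D_iu\rangle ,
\]
while for $m=1$ the same quantity is $g''(|u|)\langle a(Du),Du\rangle$. So, in every case,
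\[
\langle a(Du),D[G'(u)]\rangle\ge g'(|u|)|u|^{-1-\vartheta}|Du|^p/c-c\,{\bf 1}_{\{|u|>k\}} .
\]
Test with $\eta^pG'(u)$, where $\eta$ is a cut-off function between $Q_{1-(k+\tau)/16}$ and $Q_{1-k/16}$. By Young's inequality,
\[
g'|Du|^{p-1}\eta^{p-1}|D\eta|\le\eps g'|u|^{-1-\vartheta}|Du|^p\eta^p+c(\eps)g'|u|^{(1+\vartheta)(p-1)}|D\eta|^p .
\]
On $\{|u|>k+\tau\}$ we have $g'(|u|)\ge\tau^2/c$ and $g(|u|)\ge\tau^3|u|/c$. Hence
\begin{equation}\label{energy}
\sup_t\int|u|{\bf 1}_{S(k+\tau)}\,dx+\int_{S(k+\tau)}\frac{|Du|^p}{|u|^{1+\vartheta}}
\le c\tau^{-c}\Big(\int_{S(k)}|u|^{q_1}+\delta\Big).
\end{equation}

\emph{Gain of integrability.} Suppose that $k+2\tau\le4$ and let $d:=p/(p-1-\vartheta)$. Apply \eqref{sob} on $Q_{1-(k+\tau)/16}$ to
\[
\varphi=\eta\big(|u|^{1/d}-(k+\tau)^{1/d}\big)_+ ,
\]
where now $\eta=1$ on $Q_{1-(k+2\tau)/16}$. Both $\int|D\varphi|^p$ and $\sup_t\int\varphi^d\,dx$ are controlled by the right hand side of \eqref{energy}. Moreover $\varphi\ge\tau|u|^{1/d}/c$ on $S(k+2\tau)$, and $p(n+d)/(nd)=q_2$. Using H\"older's inequality and \eqref{interp}, and then Young's inequality and $Y\le1$, we get
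\begin{align*}
Z(k+2\tau)&\le c\tau^{-c}\big(Y(k)^{1-\varsigma}Z(k)^\varsigma+\delta\big)^\chi\\
&\le\tfrac12Z(k)+c\tau^{-c}(Y(k)+\delta)^\chi .
\end{align*}
The iteration lemma \cite[Lemma 6.1]{G} removes the term $Z(k)/2$ and gives
\begin{equation}\label{gain}
Y(l)\le Z(l)\le c(l-k)^{-c}(Y(k)+\delta)^\chi\qquad\text{for }1\le k<l\le3 .
\end{equation}

\emph{Conclusion.} We claim that $Y(2)\le\delta$. If not, the numbers $Y_i:=Y(2-2^{-i})$ all exceed $\delta$, and \eqref{gain} gives $Y_{i+1}\le c2^{ci}Y_i^\chi$. For $\eps_1$ small this forces $Y_i\to0$, a contradiction.

Now \eqref{gain} gives $Z(3)\le c\delta$. Then \eqref{energy}, with $k=3$ and $\tau=1$, gives $\int_{S(4)}|u|^{-1-\vartheta}|Du|^p\le c\delta$. Since $|Du|^{p-1}\le|u|^{-1-\vartheta}|Du|^p+|u|^{q_1}$ on $S(4)$, estimate \eqref{taileq} follows.
\end{proof}

\begin{lemma}[Bounded replacement]\label{trunc}
Let $0<\delta\le1$, and let $u$ be a SOLA with $\int_{Q_1}\Phi(|u|)\le\eps_1$ and $|\mu|(Q_1)\le\delta$. There is $U\in C^\infty(\overline{Q_{2/3}};\R^m)$, with $|U|\le5$ and $\int_{Q_{1/2}}|DU|^p\le c$, such that
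\begin{equation}\label{eqU}
U_t-\divo a(x,t,DU)=f+\divo F\qquad\text{in }Q_{2/3}
\end{equation}
and
\begin{equation}\label{errU}
\int_{Q_{2/3}}\big(\Phi(|u-U|)+|Du-DU|^{p-1}+|f|+|F|+|F|^{p'}\big)\le c\delta .
\end{equation}
If $m=1$, one can also arrange that
\begin{equation}\label{errC}
\big\|(|F|-|a(\cdot,\cdot,0)|)_+\big\|_{L^{p'}(Q_{2/3})}\le\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
For large $i$, the approximation $u_i$ satisfies the hypotheses of Lemma \ref{tail}, and $\int_{Q_1}(\Phi(|u-u_i|)+|Du-Du_i|^{p-1})\le\delta$. So we may assume that $u$ is as in that lemma.

Choose a smooth $\T\colon\R^m\to\R^m$ with $|\T(y)|\le|y|$, $\T(y)=y$ for $|y|\le4$, and $\T(y)=0$ for $|y|\ge5$. Testing with the gradients of the components of $\T$ shows that $U:=\T(u)$ solves \eqref{eqU} with
\[
f=\T'(u)\mu-\sum_{i=1}^n\T''(u)[a_i(Du),D_iu],\qquad F=\T'(u)a(Du)-a(DU),
\]
where $a_i$ is the $i$-th column of $a$. On $\{|u|\le4\}$ we have $U=u$, $DU=Du$, $f=\mu$ and $F=0$. On $\{|u|>4\}$ we have $|DU|\le c|Du|$ and
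\[
|f|+|F|+|F|^{p'}\le c|\mu|+c+c|Du|^p{\bf 1}_{\{|u|<5\}} .
\]
Thus \eqref{errU} follows from \eqref{taileq}, even on $Q_{3/4}$.

If $m=1$ we choose $\T$ differently. By \eqref{taileq}, for every integer $J\geq1$ there is an interval $[k,k+1/J]\subset[4,5]$ such that
\[
\int_{Q_{3/4}\cap\{k<|u|<k+1/J\}}(1+|Du|)^p\le c\delta/J .
\]
Take $\T$ smooth and odd, with $0\le\T'\le1$, $|\T''|\le cJ$, $\T'=1$ on $[0,k]$ and $\T'=0$ on $[k+1/J,\infty)$. Then \eqref{errU} holds uniformly in $J$. Now $F=0$ on $\{|u|\le k\}$ and $F=-a(\cdot,\cdot,0)$ on $\{|u|\ge k+1/J\}$, while the integral of $|F|^{p'}$ over the remaining layer is at most $c\delta/J$. For $J$ large, \eqref{errC} holds with $\delta^2/2$ on the right.

To make $U$ smooth, convolve it with a mollifier $\phi$ that involves only earlier times. The new right hand side is given by $f*\phi$ and $(a(DU)+F)*\phi-a(DU*\phi)$. As the support of $\phi$ shrinks, these converge to $f$ in $L^1(Q_{2/3})$ and to $F$ in $L^{p'}(Q_{2/3})$. So the estimates persist. Finally, testing \eqref{eqU} with $\eta^pU$ gives $\int_{Q_{1/2}}|DU|^p\le c$.
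\end{proof}

\subsection{Comparison estimates}
In this subsection and the next, $u$ is a SOLA and $\delta>0$ is a number such that
\begin{equation}\label{standing}
\int_{Q_1}\Phi(|u|)\le\eps_1,\qquad |\mu|(Q_1)+\omega(0;1)\le\delta\le1 ,
\end{equation}
and $U,f,F$ are given by Lemma \ref{trunc}. We freeze the coefficients by averaging:
\[
b(t,z):=\fint_{B_1}a(y,t,z)\,dy,\qquad\theta(x,t):=\fint_{B_1}\Theta(x,y,t)\,dy .
\]
The field $b$ has the same structure as $a$, and
\begin{equation}\label{theta}
|a-b|\le\theta H^{p-1},\qquad\theta\le2L,\qquad\int_{Q_1}\theta\le c\delta .
\end{equation}
In case (C) we even have $\theta\le\delta$. In that case we first subtract $b(t,0)$ from $a$. This changes neither the equation nor $\Theta$, and at most doubles $L$. So we may assume that
\begin{equation}\label{a0}
|a(x,t,0)|\le\theta(x,t) s^{p-1}\qquad\text{in case (C)}.
\end{equation}

\begin{lemma}\label{comp}
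There is a solution $h$ to $h_t-\divo b(t,Dh)=0$ in $Q_{1/4}$ such that $|h|\le c$, $\|Dh\|_{C^{0,\alpha}(Q_{1/8})}\le c$ and
\begin{equation}\label{comp1}
\int_{Q_{1/4}}\big(\Phi(|u-h|)+|Du-Dh|^{p-1}\big)\le c\delta^\beta .
\end{equation}
In case {\rm(C)}, moreover,
\begin{equation}\label{comp2}
\int_{Q_{1/4}}\Phi(|u-h|)\le c\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $w$ solve $w_t-\divo a(x,t,Dw)=0$ in $Q_{1/2}$, with $w=U$ on the parabolic boundary. Let $h$ solve the frozen system in $Q_{1/4}$, with $h=w$ on the parabolic boundary.

Both maps are bounded. Indeed, test the equation for $w$ with $(1-k/|w|)_+w$, where $k\ge5$. In case (A) the diffusion term is nonnegative, so $|w|\le5$. If $m=1$, then \eqref{mono} and \eqref{sob} give
\[
(l-k)^{p(n+2)/n}|\{|w|>l\}|\le c|\{|w|>k\}|^{1+p/n}\qquad\text{for }l>k\ge5,
\]
and Stampacchia's lemma yields $|w|\le c$. The same argument gives $|h|\le c$.

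Testing with the bounded map $U-w$ and using \eqref{errU}, we find
\[
\sup_t\int_{B_{1/2}}|U-w|^2dx+\int_{Q_{1/2}}\V(DU,Dw)\le c\delta+c\delta^{1/p'}\|DU-Dw\|_{L^p(Q_{1/2})} .
\]
By \eqref{mono} it follows first that $\int_{Q_{1/2}}|Dw|^p\le c$, and then that the left hand side is at most $c\delta^{1/p'}$. Testing with $w-h$ and using \eqref{young} and \eqref{theta} gives
\begin{equation}\label{wh}
\sup_t\int_{B_{1/4}}|w-h|^2dx+\int_{Q_{1/4}}\V(Dw,Dh)\le c\int_{Q_{1/4}}\theta^2H(Dw)^p .
\end{equation}
The right hand side is at most $c\delta^\beta$, by Theorem \ref{known}(i), H\"older's inequality and \eqref{theta}. In particular $\int_{Q_{1/4}}|Dh|^p\le c$, and Theorem \ref{known}(ii) applies to $h$. For $z_1,z_2$ bounded in $L^p$ we have $\int|z_1-z_2|^p\le c(\int\V(z_1,z_2))^{\min\{1,p/2\}}$. Together with \eqref{errU}, this proves \eqref{comp1}.

In case (C) the right hand side of \eqref{wh} is at most $c\delta^2$, so $\int_{Q_{1/4}}|w-h|\le c\delta$. Next, test the equation for $U-w$ with the truncation of $U-w$ at the levels $\pm\delta$. The primitive of this truncation is at least $\delta|U-w|-\delta^2/2$. The term with $f$ is at most $c\delta^2$. By \eqref{errC} and \eqref{a0} we have $|F|\le\theta H(DU)^{p-1}+F_1$ with $\|F_1\|_{L^{p'}}\le\delta^2$. We use \eqref{young} on $\{|U-w|<\delta\}$ for the first part and H\"older's inequality for the second. This gives
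\[
\delta\sup_t\int_{B_{1/2}}|U-w|\,dx\le c\delta^2 ,
\]
and \eqref{comp2} follows from \eqref{errU}.
\end{proof}

\subsection{Excess decay}
The first lemma holds regardless of degeneracy, but only gives smallness. The second gives a summable decay when the slope stays away from zero.

\begin{lemma}\label{flat}
For every $\eps>0$ there are $\sigma=2^{-k}\le1/8$ and $\delta_*\in(0,1]$, depending also on $\eps$, such that \eqref{standing} with $\delta=\delta_*$ implies
\[
E(\sigma)+\fint_{Q_\sigma}|Du-\xi(\sigma)|^{p-1}\le\eps .
\]
\end{lemma}

\begin{proof}
On bounded sets $b(t,\cdot)$ is H\"older continuous, uniformly in $t$. Apply \eqref{poinc}, with suprema, to $v=h-Dh(0)x$ and $G=b(t,Dh)-b(t,Dh(0))$. We obtain an affine $\ell$ with $|h-\ell|/\sigma+|Dh-D\ell|\le c\sigma^\beta$ on $Q_\sigma$. By \eqref{comp1},
\[
\fint_{Q_\sigma}\Big(\Phi\Big(\frac{|u-\ell|}\sigma\Big)+|Du-D\ell|^{p-1}\Big)\le c\sigma^\beta+c(\sigma)\delta^\beta .
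\]
In view of \eqref{slope}, it suffices to choose first $\sigma$ and then $\delta_*$ small.
\end{proof}

\begin{lemma}\label{decay}
For every $\eps\in(0,1)$ there are $\sigma=2^{-l}\le1/16$, $e_*\in(0,1]$ and $c_*$, depending also on $\eps$, with the following property. If \eqref{standing} holds and, for some $\xi\in\R^{m\times n}$,
\[
\eps\le|\xi|\le1,\qquad e:=\fint_{Q_1}\Phi(|u-\xi x|)+\delta\le e_* ,
\]
then $E(\sigma)\le e/2+c_*\delta$.
\end{lemma}

\begin{proof}
In this proof constants and exponents may depend on $\eps$. It is enough to show that, for $e$ small and all $\sigma\le1/16$,
\begin{equation}\label{goal}
E(\sigma)\le c\sigma^\alpha e+c(\sigma)\big(e^{1+1/N}+\delta\big).
\end{equation}

\emph{Cases {\rm(A)} and {\rm(B)}: the energy.} Put $v:=U-\xi x$ and $\W:=(1+|Dv|)^{p-2}|Dv|^2$. Then $|v|\le6$, $\int_{Q_{2/3}}|v|\le ce$, and $\W$ is comparable to $\V(DU,\xi)$. Since $b$ does not depend on $x$,
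\[
v_t-\divo[a(x,t,DU)-a(x,t,\xi)]=f+\divo\tilde F,\qquad\tilde F:=F+a(x,t,\xi)-b(t,\xi).
\]
By \eqref{errU} and \eqref{theta}, $\int_{Q_{2/3}}(|\tilde F|+|\tilde F|^{p'})\le c\delta$.

Test with $\eta^\Lambda v$, where $\Lambda=\max\{2,p\}$ and $\eta$ is a cut-off function with bounded derivatives. For every $\tau\in(0,1)$ we have
\begin{gather*}
\eta^{\Lambda-1}|D\eta||v|(1+|Dv|)^{p-2}|Dv|\le\tau\eta^\Lambda\W+c(\tau)|v|^2,\\
|\tilde F||Dv|\le\tau\W+|\tilde F|+c(\tau)|\tilde F|^{p'} .
\end{gather*}
For the first inequality, distinguish whether or not $|v||D\eta|\le\tau\eta|Dv|$, and use $|v|\le6$. For the second, distinguish whether or not $|Dv|\le1$. As $v$ is bounded, the remaining terms containing $f$ and $\tilde F$ contribute at most $c\delta$. So \eqref{mono} gives
\begin{equation}\label{cacc}
\sup_{-\rho^2<t<0}\int_{B_\rho}|v|^2dx+\int_{Q_\rho}\W\le c\int_{Q_\varrho}|v|^2+c\delta
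\end{equation}
for $(\rho,\varrho)=(1/2,2/3)$ and for $(\rho,\varrho)=(1/4,1/3)$.

For the first pair the right hand side is at most $ce$. Let $\varphi:=\eta(x)|v|^2$, with $\eta$ a cut-off function between $B_{1/3}$ and $B_{1/2}$. Since $|v||Dv|\le|v|+c\W$, on $Q_{1/2}$ we have $\int|D\varphi|\le ce$ and $\sup_t\int\varphi\,dx\le ce$. The inequalities of H\"older and Sobolev on time slices give
\[
\int_{Q_{1/3}}|v|^{2+2/n}\le c\Big(\sup_t\int\varphi\,dx\Big)^{1/n}\int_{Q_{1/2}}|D\varphi|\le ce^{1+1/n}.
\]
Interpolating, we obtain
\[
\int_{Q_{1/3}}|v|^2\le\Big(\int_{Q_{1/3}}|v|\Big)^{2/N}\Big(\int_{Q_{1/3}}|v|^{2+2/n}\Big)^{n/N}\le ce^{1+1/N}.
\]
Now \eqref{cacc} for the second pair yields
\begin{equation}\label{super}
\int_{Q_{1/4}}\W\le c\big(e^{1+1/N}+\delta\big).
\end{equation}

\emph{Cases {\rm(A)} and {\rm(B)}: linearization.} With $\mathcal A(t):=\partial_zb(t,\xi)$ we have $v_t-\divo(\mathcal A(t)Dv)=f+\divo R$, where
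\[
R:=F+[a(x,t,DU)-b(t,DU)]+[b(t,DU)-b(t,\xi)-\mathcal A(t)Dv].
\]
The first bracket is bounded by $c\theta+c\W$. The second is bounded by $c\W$: use Taylor's formula where $|Dv|\le\eps/2$, and \eqref{asp} elsewhere. Hence, by \eqref{super},
\[
\int_{Q_{1/4}}(|f|+|R|)\le c\big(e^{1+1/N}+\delta\big).
\]
Write $v=v_1+v_2$ as in Lemma \ref{linear}. Then $\int_{Q_{1/4}}|v_1|\le c(e^{1+1/N}+\delta)$ and $\int_{Q_{1/4}}|v_2|\le ce$. So there is an affine $\ell$ with $|v_2-\ell|\le c\sigma^2e$ on $Q_\sigma$, and $v_1=v-v_2$ is bounded by $c$ on $Q_{1/8}$. The decomposition
\[
u-\xi x-\ell=(u-U)+v_1+(v_2-\ell)
\]
and \eqref{errU} now give \eqref{goal}.

\emph{Case {\rm(C)}.} Put $v:=h-\xi x$. By \eqref{comp2}, $\int_{Q_{1/4}}|v|\le ce$. Average $Dv$ against a smooth bump of small width $\rho$ and use the H\"older bound for $Dh$. This gives
\[
\sup_{Q_{1/10}}|Dv|\le c\rho^\alpha+c\rho^{-N-1}e\le\eps/2 ,
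\]
if first $\rho$ and then $e_*$ are chosen small. Thus $\eps/2\le|Dh|\le2$ in $Q_{1/10}$, and there $v$ and its spatial difference quotients solve linear, uniformly parabolic equations in divergence form. The local sup-estimate, Caccioppoli's inequality and the De Giorgi--Nash--Moser theorem give $\|Dv\|_{C^{0,\alpha}(Q_{1/16})}\le ce$.

Since $b(t,\cdot)$ is Lipschitz on $\{|z-\xi|\le\eps/2\}$, inequality \eqref{poinc} provides an affine $\ell$ with $|h-\ell|\le c\sigma^{1+\alpha}e$ on $Q_\sigma$. Together with \eqref{comp2}, this gives \eqref{goal}.
\end{proof}

\subsection{The initial scale}
The next lemma converts the gradient average in \eqref{hyp} into smallness of the excess. It uses no regularity in $x$.

\begin{lemma}\label{start}
Let $q>q_0$. For every $\eps>0$ there is $\delta>0$, depending also on $q$ and $\eps$, such that every SOLA with
\begin{equation}\label{smallq}
\fint_{Q_1}(|Du|+s)^q+|\mu|(Q_1)\le\delta
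\end{equation}
satisfies $\inf_{y_0}\fint_{Q_{1/8}}\Phi(8|u-y_0|)\le\eps$.
\end{lemma}

\begin{proof}
We may assume that $\eps|Q_1|<\eps_1$. We write $o(1)$ for quantities which tend to zero with $\delta$, uniformly in $u$.

Suppose first that, in addition, $\int_{Q_1}\Phi(|u|)\le\eps_1$, and take $U$ from Lemma \ref{trunc}. By \eqref{errU} and \eqref{smallq}, $H(DU)$ is $o(1)$ in measure on $Q_{1/2}$. It is also bounded in $L^p(Q_{1/2})$. Hence $\int_{Q_{1/2}}(|DU|+|a(DU)|)=o(1)$, and \eqref{poinc}, \eqref{eqU} and \eqref{errU} give
\begin{equation}\label{local}
\inf_{y_0}\int_{Q_{1/2}}\Phi(|u-y_0|)=o(1).
\end{equation}

We remove the additional assumption by a backward induction. Let $\lambda_k:=2^{Mk}$ and $P_k(X):=P(X;2^{-k-3},\lambda_k)$, and let $\rho_k$ be the spatial radius of $P_k(X)$. Put $K_0:=\{0\}$ and $K_{k+1}:=\bigcup_{X\in K_k}\overline{P_k(X)}$. All the cylinders $P_k(X)$ with $X\in K_k$ lie in $Q_{1/2}$. Set
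\[
e_k:=\sup_{X\in K_k}\inf_{y_0}\fint_{P_k(X)}\Phi\Big(\frac{|u-y_0|}{\lambda_k\rho_k}\Big).
\]
Since $q>q_0$ and $\beta_0>0$, by \eqref{P} we can fix $M\equiv M(n,p,q)$ so large that two things hold. First, $e_k\to0$, because $u\in L^\kappa$. Second, after any of these cylinders is rescaled to $Q_1$, condition \eqref{smallq} holds with $c\delta$ in place of $\delta$.

Assume that $e_{k+1}\le\eps$ and let $X\in K_k$. Then \eqref{local} applies, after rescaling, on each $P_{k+1}(X')$ with $X'\in\overline{P_k(X)}$. Now rescale $P_k(X)$ to $Q_1$. The half-size cylinders on which \eqref{local} holds become translates of a single cylinder independent of $k$, and the ratio $\lambda_{k+1}\rho_{k+1}/(\lambda_k\rho_k)$ is also independent of $k$. A fixed finite family of these translates covers $Q_1$ and has connected union. Comparing the constants $y_0$ on the overlaps gives $e_k=o(1)$, uniformly in $k$.

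So, for $\delta$ small, $e_{k+1}\le\eps$ implies $e_k\le\eps$. As $e_k\to0$, we conclude that $e_0\le\eps$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{classic}}

\subsection{Proof of Theorem \ref{main}}
After rescaling we have $X_0=0$, $r=\lambda=1$ and $s\le1$. We denote by $C$ the constant of the statement, which is chosen in Step 3.

\subsection*{Step 1: Basic setup}
For $j\ge0$ put $r_j:=2^{-j-3}$ and
\[
E_j:=E(r_j),\qquad\xi_j:=\xi(r_j),\qquad\delta_j:=\frac{|\mu|(Q_{r_j})}{r_j^{N-1}}+\omega(0;r_j).
\]
Since $\omega(0;r_j)\le c\,\omega(0;\varrho)$ for $r_j\le\varrho\le2r_j$, and similarly for the measure,
\begin{equation}\label{sum}
\sum_{j\ge i}\delta_j\le c\,{\bf I}_1^\mu(0;2r_i)+c\,{\bf D}(0;2r_i)\le c/C .
\end{equation}

Call $j$ \emph{admissible} if $E_j+|\xi_j|\le\eps_0$. For such $j$, rescale $Q_{r_j}$ to $Q_1$ with $\lambda=1$, subtracting the value at $0$ of the minimizing affine map. The new solution satisfies $\int_{Q_1}\Phi(|\tilde u|)\le c\eps_0$. We fix $\eps_0\in(0,1)$ so that this is at most $\eps_1$. Then the following facts hold for every admissible $j$.
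\begin{itemize}
\item[(a)] $|\xi_{j+1}-\xi_j|\le c_0E_j$.
\item[(b)] For every $\eps>0$ there are $k$ and $\delta_*>0$ such that $\delta_j\le\delta_*$ implies
\[
E_{j+k}+\fint_{Q_{r_{j+k}}}|Du-\xi_{j+k}|^{p-1}\le\eps .
\]
\item[(c)] For every $\eps\in(0,1)$ there are $l$, $e_*>0$ and $c_1$ such that $|\xi_j|\ge\eps$ and $E_j+\delta_j<e_*$ imply
\[
E_{j+l}\le\tfrac12E_j+c_1\delta_j .
\]
\end{itemize}
Here (a) follows from \eqref{slope}, (b) from Lemma \ref{flat}, and (c) from Lemma \ref{decay} on letting $\delta\downarrow\delta_j$. None of the constants depends on $j$.

\subsection*{Step 2: The slopes do not drift}
We claim that for every $\eps\in(0,1)$ there is $\tau(\eps)\in(0,\eps]$ with the following property. If every $j\in[i,J)$ is admissible with $E_j\le\tau(\eps)$, and if $\sum_{j\ge i}\delta_j\le\tau(\eps)$, then
\begin{equation}\label{drift}
|\xi_J-\xi_i|\le5\eps .
\end{equation}

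Take $l,e_*,c_1$ from (c), and choose $\tau=\tau(\eps)$ with $2\tau<e_*$ and $2c_0(l+c_1)\tau\le\eps$. Suppose that $|\xi_j|\ge\eps$ for all $j$ in an interval $[i',J')\subset[i,J)$. By (c), the sum $S$ of the $E_j$ over this interval satisfies $S\le l\tau+S/2+c_1\tau$. Then (a) gives
\[
|\xi_{J'}-\xi_{i'}|\le c_0S\le\eps .
\]
This proves \eqref{drift} if $|\xi_j|\ge\eps$ throughout $[i,J)$. Otherwise let $j_1$ and $j_2$ be the first and the last index in $[i,J)$ with $|\xi_j|<\eps$. Apply the last display to $[i,j_1)$ and to $[j_2+1,J)$. Since $|\xi_{j_2}-\xi_{j_1}|\le2\eps$ and $|\xi_{j_2+1}-\xi_{j_2}|\le c_0\tau\le\eps$, we obtain \eqref{drift}.

\subsection*{Step 3: Induction}
Let $\eps:=\eps_0/7$ and $\tau:=\tau(\eps)$. Let $k$ and $\delta_*$ be given by (b), with $\tau$ in place of $\eps$. By \eqref{slope},
\[
E_j+\Phi(|\xi_j|)\le c(k)\inf_{y_0}\fint_{Q_{1/8}}\Phi(8|u-y_0|)\qquad\text{for }j\le k .
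\]
The right hand side is as small as we wish if $C$ is large. Under \eqref{hyp} this follows from Lemma \ref{start}; for the version with \eqref{zero} it follows from H\"older's inequality. Recalling \eqref{sum}, we fix $C$ so that
\[
E_j+|\xi_j|\le\tau\quad\text{for }j\le k,\qquad\sum_{j\ge0}\delta_j\le\min\{\tau,\delta_*\}.
\]

We claim that every $j$ is admissible and satisfies $E_j\le\tau$. This is true for $j\le k$. Let $J>k$ and suppose that it is true for all $j<J$. Then (b), applied at the index $J-k$, gives $E_J\le\tau$. By \eqref{drift}, $|\xi_J|\le|\xi_0|+5\eps\le6\eps$. Hence $E_J+|\xi_J|\le7\eps=\eps_0$, and the claim follows.

\subsection*{Step 4: Convergence}
All indices are admissible and $\delta_j\to0$. So (b) shows that
\[
E_j+\fint_{Q_{r_j}}|Du-\xi_j|^{p-1}\to0 .
\]
For any $\eps$, Step 2 therefore applies when $i$ is large. Thus $(\xi_j)$ is a Cauchy sequence, and its limit has norm at most $\eps_0<1$. It follows that $0$ is a Lebesgue point and that $|Du(0)|\le1$. For fixed $\lambda$, intrinsic and standard cylinders define the same Lebesgue points, so scaling back completes the proof. \qed

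\begin{remark}\label{uniform}
The rate of convergence in Step 4 depends only on the structural constants and on the rate at which the sums in \eqref{sum} tend to zero. In the original variables put
\[
\Pi_ju(X_0):=\frac{n+2}{(rr_j)^2}\fint_{Q^\lambda_{rr_j}(X_0)}u\otimes(x-x_0).
\]
This operator reproduces the gradient of an affine map, so $|\Pi_ju(X_0)-\lambda\xi_j|\le c\lambda E_j$. Hence, for fixed $r$ and $\lambda$, we have $\Pi_ju(X_0)\to Du(X_0)$ uniformly over any family of solutions and points which satisfy the hypotheses of Theorem \ref{main}, and for which ${\bf I}^\mu_{1,\lambda}(X_0;\varrho)+{\bf D}_\lambda(X_0;\varrho)\to0$ uniformly as $\varrho\to0$.
\end{remark}

\subsection{Proof of Theorem \ref{classic}}
Let $C$ be the constant of Theorem \ref{main}, and choose $R_0$ with $C\int_0^{R_0}\omega^*(\varrho)\,d\varrho/\varrho\le1$. Let $\lambda\ge1$ be the right hand side of the asserted estimate. If $c$ is large, then \eqref{P} shows that \eqref{hyp} holds on $P(X_0;r,\lambda)$. Also $C\,{\bf D}_\lambda(X_0;r_\lambda)\le1$, since $r_\lambda\le R_0$. Theorem \ref{main} gives the result. \qed

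\section{Proof of Theorems \ref{cont} and \ref{exist}}

\subsection{Proof of Theorem \ref{cont}}
Let $K\subset\Omega_T$ be compact. Fix $r\le R_0$ so that $Q_r(X)\Subset\Omega_T$ and ${\bf I}^\mu_1(X;r)\le1$ for all $X\in K$. By \eqref{P} there is a single $\lambda\geq1$ for which Theorem \ref{main}, in the version with \eqref{zero}, applies on every $P(X;r,\lambda)$ with $X\in K$. By \eqref{P}, \eqref{dmo} and Remark \ref{uniform}, $Du$ is the uniform limit on $K$ of the continuous maps $\Pi_ju$. \qed

\subsection{Proof of Theorem \ref{exist}}
Let $\mu_i:=\mu*\phi_i$, where the mollifiers $\phi_i$ are supported in $\{t>0\}$. Then \eqref{limsup} holds. Let $u_i$ be the energy solution with datum $\mu_i$ and zero parabolic boundary values, given by the theory of monotone operators.

\subsection*{Step 1: Convergence of the maps}
Take $\vartheta,d,q_1,q_2$ as in the proof of Lemma \ref{tail}. Testing with $(1-(1+|u_i|)^{-\vartheta})u_i/|u_i|$ gives a bound, independent of $i$, for
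\[
\sup_t\int_\Omega|u_i|\,dx+\int_{\Omega_T}\frac{|Du_i|^p}{(1+|u_i|)^{1+\vartheta}} .
\]
Applying \eqref{sob} to $(1+|u_i|)^{1/d}-1$ bounds $u_i$ in $L^{q_2}$. Since $q_2>q_1$, Young's inequality then bounds $Du_i$ in $L^{q_3}$ for some $q_3>p-1$.

For $\T\in C_c^\infty(\R^m;\R^m)$ with $\T(0)=0$, the maps $\T(u_i)$ are bounded in $L^p(-T,0;W_0^{1,p})$. By the identity in the proof of Lemma \ref{trunc}, their time derivatives are bounded in $L^{p'}(-T,0;W^{-1,p'})+L^1$. So they are relatively compact in $L^1$, by \cite{S}. As $\T$ is arbitrary and $q_2>\kappa$, a subsequence of $(u_i)$ converges in $L^\kappa(\Omega_T)$.

\subsection*{Step 2: Convergence of the gradients}
Fix a compact set $K\subset\Omega_T$, a small radius $r\le R_0$ and a number $\Lambda>1$. By Fubini's theorem,
\[
\int{\bf I}_1^{\mu_i}(X;\varrho)\,dX\le c\varrho|\mu|(\Omega_T).
\]
Hence, outside a set $A_i$ with $|A_i|\le cr|\mu|(\Omega_T)/\Lambda$,
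\[
{\bf I}_1^{\mu_i}(X;2^{-k}r)\le\Lambda2^{-k/2}\qquad\text{for all }k\ge0 .
\]
As in the previous proof, Theorem \ref{main} applies to $u_i$ at every point of $K\setminus A_i$, with one $\lambda$ independent of $i$. Let $\eps>0$. Remark \ref{uniform} gives an index $j$, independent of $i$, such that $|Du_i-\Pi_ju_i|\le\eps$ a.e.\ on $K\setminus A_i$. Therefore
\[
|Du_i-Du_{i'}|\le2\eps+c(j,r,\lambda)\|u_i-u_{i'}\|_{L^1}\qquad\text{a.e. on }K\setminus(A_i\cup A_{i'}).
\]
Since $K$, $\Lambda$ and $\eps$ are arbitrary, $(Du_i)$ is a Cauchy sequence in measure. The bound in $L^{q_3}$ gives convergence in $L^{p-1}(\Omega_T)$, so the limit is a SOLA. \qed

\section{Proof of Theorem \ref{ell}}

Now $\kappa=p-1$, which may be less than one. The function $\Phi$ is defined by the same formula and keeps the properties listed in Section 2.1. The restriction $p>2n/(n+1)$ entered the proof of Theorem \ref{main} only through Lemmas \ref{tail}, \ref{comp} and \ref{start}. We adapt these in turn.

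In Lemma \ref{tail} we use balls and spatial cut-off functions. There is no time term, so the gradient part of \eqref{energy} holds with $q_1:=(1+\vartheta)(p-1)$. We replace \eqref{sob} by Sobolev's inequality $\int|\varphi|^{p\chi}\le c(\int|D\varphi|^p)^\chi$, which leads to $q_2:=\chi(p-1-\vartheta)$. As $\vartheta\to0$, we have $q_1\to\kappa$ and $q_2\to\chi\kappa>\kappa$. So \eqref{interp} can be arranged for every $p>1$, and $Z$ is finite because $q_2<p\chi$. The rest of that proof is unchanged, and Lemma \ref{trunc} now produces $U,f,F$ independent of time.

In Lemma \ref{comp} we let $w$ and $h$ solve the Dirichlet problems on $B_{1/2}$ and $B_{1/4}$. The same test functions show that they are bounded and give the same estimates for $\V$. The distances between $U$, $w$ and $h$ are then controlled by Poincar\'e's inequality. The stationary form of Theorem \ref{known} holds for all $p>1$. Part (i) follows from Gehring's lemma \cite[Chapter 6]{G}. Part (ii) is contained in \cite[Theorem 1.1]{BDGLS} in case (A), and in \cite{T} in case (B). This proves \eqref{comp1}. Lemma \ref{flat}, and cases (A) and (B) of Lemma \ref{decay}, then apply as written to time-independent maps.

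In Lemma \ref{start} we replace $P_k(X)$ by the ball $B_{2^{-k-3}}(x)$. Rescaling $B_\varrho$ at height $\lambda$ turns the mass of the datum into $\lambda^{1-p}\varrho^{1-n}|\mu|(B_\varrho)$. So the proof works with $q_0=0$ and $\beta_0=p-1$.

Finally, let $\lambda^{p-1}$ be any number larger than the right hand side in the statement, and rescale $B_r(x_0)$ to $B_1$ at height $\lambda$. If $c$ is large, Steps 1--4 of the proof of Theorem \ref{main} show that $x_0$ is a Lebesgue point and that $|Du(x_0)|\le\lambda$. \qed

\section{Proof of Theorem \ref{sharp}}

\subsection*{Step 1: Concentrated solutions}
We construct a bounded solution $W$ to $W_t=\divo(|DW|^{p-2}DW)$ in $\R^n\times(-p',1)$, with continuous gradient $DW\in L^p\cap L^\infty$, such that
\begin{equation}\label{W}
|DW(0)|\ge1/\eps,\qquad\sup_t\int_{B_\varrho}|W|\,dx\le\eps\varrho\quad\text{for all }\varrho\ge1 .
\end{equation}

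Let first $p<2n/(n+1)$. Let $Z$ solve the Cauchy problem with a nonzero initial datum in $C^\infty_c(\R^n)$. The energy estimate and the contraction properties in $L^1$ and $L^\infty$ give $DZ\in L^p$ and $Z\in L^\infty(0,\infty;L^1\cap W^{1,\infty})$. Moreover $DZ$ is continuous for $t>0$, by \cite{BDGLS}. Choose $(x_1,t_1)$ with $t_1>0$ and $DZ(x_1,t_1)\ne0$, and set
\[
W(x,t):=Ak^nZ\big(x_1+kx,\ t_1+A^{p-2}k^{(n+1)p-2n}t\big).
\]
This is a solution with $\|W(t)\|_{L^1}\le A\|Z(0)\|_{L^1}$ and $|DW(0)|=Ak^{n+1}|DZ(x_1,t_1)|$. Choose $A$ small and then $k$ large. Since $(n+1)p<2n$, the solution is then defined for $t>-p'$, and \eqref{W} holds.

For $p=2n/(n+1)$ we use the classical Barenblatt-type solution
\[
W:=A\big(|x-Ae_1|^{p'}+\rho(t)^{p'}\big)^{-n/p'},\qquad\rho(t):=A\exp\big(n^{p-1}A^{p-2}t\big),
\]
with $0<A<1$. Its flux is $|DW|^{p-2}DW=-n^{p-1}A^{p-2}(x-Ae_1)W$, from which the equation is checked directly. We have $|DW(0)|=A^{-n}/c(n)$. For $t>-p'$ and $\varrho\ge1$,
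\[
\int_{B_\varrho}W\,dx\le cA\big(1+\log\varrho+\log(1/A)+A^{p-2}\big).
\]
So \eqref{W} holds for $A$ small.

\subsection*{Step 2: Switching on and rescaling}
Let $\psi(t):=\min\{1,(t+2)_+\}$ and $\tau(t):=\int_0^t\psi^{p-2}$, so that $\tau$ maps $(-2,1)$ onto $(-p',1)$. Put
\[
\tilde u(x,t):=\psi(t)W(x,\tau(t))\quad\text{for }-2<t<1,\qquad\tilde u:=0\quad\text{for }t\le-2 .
\]
Then $\tilde u$ solves the equation with the bounded datum $\tilde\mu=\psi'(t)W(x,\tau(t))$, which vanishes unless $-2\le t\le-1$. By \eqref{W},
\[
{\bf I}_1^{\tilde\mu}(0;\infty)\le\eps\int_1^\infty\varrho^{-n}\frac{d\varrho}\varrho\le\frac\eps2,\qquad|D\tilde u(0)|\ge\frac1\eps .
\]
Both quantities are unchanged on passing to $u(x,t):=\sigma\tilde u(x/\sigma,t/\sigma^2)$. As $\sigma\to0$, the norms $\|u\|_{L^\infty}$ and $\|Du\|_{L^p}$ tend to zero while $\|Du\|_{L^\infty}$ stays fixed. Hence $\|Du\|_{L^q(Q_1)}\to0$, and a small $\sigma$ gives the required solution. \qed

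\end{document}
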